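\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\newtheorem*{prop}{Proposition}

\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\rk}{rank}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\bfP}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{A Schwarz list in every weight}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Write $(a)_n=a(a+1)\cdots(a+n-1)$. The numbers
\[
\frac{(30n)!\,n!}{(15n)!\,(10n)!\,(6n)!},
\qquad
49^n\,\frac{(1/7)_{100n}}{(1/7)_{99n}\;n!},
\qquad n=0,1,2,\ldots
\]
are integers. The first sequence is Chebyshev's, and the second is a binomial coefficient with its denominator cleared. Their generating series satisfy hypergeometric equations of orders $8$ and $100$, yet five and three factorials suffice to write them down. Both series are algebraic. Rodriguez-Villegas \cite{RV} showed that a ratio of factorials of exponential growth has an algebraic generating series exactly when it is integral and has one more factorial below than above. Such ratios are therefore governed by Beukers and Heckman's extension \cite{BH} of Schwarz's list, which consists of a few infinite families and finitely many sporadic cases.

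Is there such a list when the monodromy group is infinite? We show that there is one in every Hodge weight, covering all orders and all rational parameters at once. The list of Beukers and Heckman is the case of weight zero.

Let $\alpha_1,\ldots,\alpha_r,\beta_1,\ldots,\beta_r$ be rational numbers with $\alpha_i-\beta_j\notin\Z$. The solutions of the operator
\begin{equation}\label{op}
L:=\prod_{j=1}^r(\theta+\beta_j-1)-\lambda\prod_{j=1}^r(\theta+\alpha_j),
\qquad \theta=\lambda\frac d{d\lambda},
\end{equation}
form an irreducible local system on $\bfP^1\setminus\{0,1,\infty\}$. It depends only on
\[
D:=\sum_j[\alpha_j]-\sum_j[\beta_j]\in\Z[\Q/\Z]
\]
(see \cite[\S3]{BH}), and we denote it by $\HH_D$. We call the elements of $\Z[\Q/\Z]$ {\it divisors} and view them as finitely supported functions on $\Q/\Z$. Every non-zero divisor of degree zero arises in this way. The Galois group $G=\widehat\Z^\times$ acts on divisors through multiplication on $\Q/\Z$.

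Put $\psi(x)=\frac12-\{x\}$. The {\it Landau function} of a divisor is
\[
\LL_D(x):=\sum_\alpha D(\alpha)\,\psi(x-\alpha).
\]
It has mean zero and jumps by $D(\alpha)$ at $\alpha$. We ignore its values at the jumps. If $D$ has degree zero then $\LL_D$ is a step function, and we define the {\it weight} of $D$ to be
\[
w(D):=\max_{\sigma\in G}\;\osc\LL_{\sigma D}-1,
\qquad \osc:=\max-\min.
\]
The name is justified by Fedorov's formula \cite[Theorem 1]{F}. It shows that the polarizable complex variation of Hodge structure on $\HH_D$ has exactly $\osc\LL_D$ non-zero Hodge numbers, and that they are consecutive. The interlacing criterion of \cite{BH} says that $w(D)=0$ if and only if the monodromy is finite.

A {\it polygon} is a coset of a finite subgroup of $\Q/\Z$. The {\it length} $\ell(D)$ is the least number of terms in an expression of $D$ as a sum of indicator functions of polygons, each taken with a sign. We write such a sum as
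\[
D_{\gamma,\delta}:=\sum_{i=1}^\ell\sgn(\gamma_i)\,\one_{\{\alpha\,:\,\gamma_i\alpha=\delta_i\}},
\qquad \gamma_i\in\Z\setminus\{0\},\quad \delta_i\in\Q/\Z.
\]
Its degree is $\sum\gamma_i$, and $\sigma D_{\gamma,\delta}=D_{\gamma,\sigma\delta}$. Wherever no argument on the right is an integer we have
\begin{equation}\label{saw}
\LL_{D_{\gamma,\delta}}(x)=\sum_{i=1}^\ell\psi(\gamma_ix-\delta_i).
\end{equation}
Ratios of factorials are the case $\delta=0$. Up to notation, the pairs $(\gamma,\delta)$ are the gamma triples of Abdelraouf \cite{A}.

Let $\T=\R/\Z$. A {\it torsion coset} in $\T^\ell$ is a translate of a closed connected subgroup by a torsion point. A {\it family} is given by an integer $\ell$, a subgroup $N$ of $\{\gamma\in\Z^\ell:\sum\gamma_i=0\}$, and a torsion coset $C\subset\T^\ell$. Its members are the non-zero divisors $D_{\gamma,\delta}$, where $\gamma\in N$ has no zero entry and $\delta$ is a torsion point of $C$.

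\begin{thm}\label{list}
For every $w\geq0$ there are finitely many families whose members are precisely the non-zero divisors of degree zero and weight at most $w$. These families can be computed from $w$.
\end{thm}

Twisting by a power of $\lambda$, that is $\delta\mapsto\delta+a\gamma$, preserves the weight, and so does scaling $\gamma$. The families that reduce to a single divisor under these two operations are the sporadic cases.

The difficulty in Theorem \ref{list} is that neither the order $r$ nor the denominators of the parameters are bounded. What overcomes it is a bound for the length in terms of the weight alone, and we can find its true size.

\begin{thm}\label{length}
The length of a divisor of degree zero and weight at most $w$ is bounded in terms of $w$. As $w\to\infty$, the largest such length is
\[
w^2\cdot2^{(2+o(1))\log w/\log\log w}.
\]
\end{thm}

This has a geometric consequence. Euler's integral finds $\HH_D$ in varieties of dimension $r-1$ (see \cite{KV}), whereas Hodge theory only requires dimension at least $w(D)$. It turns out that the order plays no role.

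\begin{thm}\label{geom}
Let $D\neq0$ have degree zero and put $k=\ell(D)-1$. There is a family $X_\lambda$ of smooth affine varieties of dimension $k$, over a dense Zariski open subset of the $\lambda$-line, such that $\HH_D$ is a subquotient of the local system $H_k(X_\lambda,\C)$. Hence every hypergeometric local system of weight $w$ comes from varieties of dimension at most $w^{2+o(1)}$.
\end{thm}

It also explains the shape of our two examples.

\begin{cor}
Let $\alpha_j,\beta_j\in(0,1]$ be rational with $\alpha_i\ne\beta_j$, and suppose that exactly $d\geq1$ of the $\beta_j$ equal $1$. Put $u_n=\prod_j(\alpha_j)_n/(\beta_j)_n$. There is a positive integer $M$ with $M^nu_n\in\Z$ for all $n$ if and only if $w(D)=d-1$. For fixed $d$ these sequences therefore lie in finitely many families, and each has the form
\[
u_n=c^n\prod_{i=1}^\ell(a_i)_{\nu_in}^{\pm1},
\qquad c,a_i\in\Q,\quad \nu_i\in\Z_{>0},
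\]
with $\ell$ bounded in terms of $d$, and $\ell\leq d^{2+o(1)}$ as $d\to\infty$.
\end{cor}

For ratios of factorials much of this is known. Bober \cite{B1} extracted the list for $d=1$ from \cite{RV} and \cite{BH}. Borisov \cite{Bo} conjectured that the number of factorials is bounded in terms of $d$, and Bell and Bober \cite{BB} proved it. Bober \cite{B2} showed that the integral ratios fill finitely many linear spaces. Schmerling and Soundararajan improved the bound to $O(d^2(\log\log d)^2)$; see \cite{S}, which also records unpublished work of Bombieri and Bourgain. The corresponding varieties of small dimension are studied in \cite{BCM} and \cite{RV2}, and their analogues for gamma triples in \cite{A}.

From \cite{BB} we take the idea of studying the mean square of the Landau function, and from \cite{S} that of removing one prime at a time. Those papers can start from the unique expression of a Galois invariant divisor in terms of subgroups. A general divisor has many expressions in terms of polygons, and a short one has to be constructed. The answer changes as well: by Theorem \ref{length}, the factor $(\log\log w)^2$ that suffices over $\Q$ does not suffice in general.

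\medskip

We begin with the upper bound in Theorem \ref{length}. For a divisor $D$ of any degree put
\[
\|D\|^2:=12\int_G\int_0^1\LL_{\sigma D}(x)^2\,dx\,d\sigma,
\]
where $G$ has total mass $1$. This is a positive definite quadratic form. A function of mean zero and oscillation $W$ has mean square at most $W^2/4$, so in degree zero
\begin{equation}\label{var}
\|D\|^2\leq3\,(w(D)+1)^2.
\end{equation}
The upper bound, and with it the finiteness of the largest length for every $w$, thus follows from the next statement.

\begin{prop}
As $R\to\infty$, every divisor with $\|D\|^2\leq R$ satisfies
\[
\ell(D)\leq R\cdot2^{(1+o(1))\log R/\log\log R}.
\]
\end{prop}

First we observe that the form is a tensor product over the primes. Write $e(x)=e^{2\pi ix}$. The Fourier series of $\psi$ gives
\[
\langle[\alpha],[\beta]\rangle
=\frac1{\zeta(2)}\sum_{k\geq1}\frac1{k^2}\int_Ge\bigl(k\sigma(\alpha-\beta)\bigr)\,d\sigma.
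\]
Choose $k$ with probability $k^{-2}/\zeta(2)$ and choose $\sigma$ uniformly. The components of $k\sigma\in\prod_p\Z_p$ are then independent. The component at $p$ has valuation $j$ with probability $(1-p^{-2})p^{-2j}$, and its unit part is uniform. Hence $\langle[\alpha],[\beta]\rangle$ is the product of the inner products of the $p$-primary components.

Let $A_p=\Z[1/p]/\Z$. For $x,y\in A_p$ we have $\langle[x],[x]\rangle=1$, and if $x-y$ has order $p^j>1$ then
\[
\langle[x],[y]\rangle=p^{-2j}-\frac{(1-p^{-2})p^{-2(j-1)}}{p-1}=-\frac p{\ord(x-y)^2}.
\]
We call the polygons contained in $A_p$ {\it balls}. Two balls are nested or disjoint, and a ball with more than one point is the union of $p$ {\it children}. Summing a geometric series gives
\begin{equation}\label{tail}
\sum_{y\in A_p\setminus B}\frac p{\ord(x-y)^2}=\frac1{|B|}
\qquad\text{for every ball $B$ and every $x\in B$.}
\end{equation}

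Let $\Lambda_m$ be the lattice of divisors supported on $\frac1m\Z/\Z$. Write $m=p^tm'$ with $p\nmid m'$, and put $B_0=p^{-t}\Z/\Z$. An element $v\in\Lambda_m$ is the same thing as a function $A_p\to\Lambda_{m'}$ supported on $B_0$. By the case $|B|=1$ of \eqref{tail}, its squared norm is a Dirichlet energy:
\begin{equation}\label{energy}
\|v\|^2=\frac p2\sum_{\substack{x,y\in A_p\\ x\neq y}}\frac{\|v(x)-v(y)\|^2}{\ord(x-y)^2}.
\end{equation}

\begin{lem}\label{min}
Every non-zero divisor has norm at least $1$.
\end{lem}

\begin{proof}
We use induction on the number of primes dividing $m$, the case $m=1$ being clear. Let $0\neq v\in\Lambda_m$, and let $B\subset A_p$ be a smallest ball on which $v$ is not constant. Then $v$ is constant on each child of $B$. At least $p-1$ unordered pairs of children carry different values, and each such pair contributes at least $1/p$ to \eqref{energy}. Moreover, for every $y\notin B$ there are at least $|B|/p$ points $x\in B$ with $v(x)\neq v(y)$. By \eqref{tail} these pairs contribute at least a further $1/p$.
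\end{proof}

An {\it expansion} of $v\in\Lambda_m$ at $p$ is an identity
\[
v=\sum_{B\subset B_0}\one_B\otimes v_B,\qquad v_B\in\Lambda_{m'},
\]
where $B$ runs over balls. Its {\it cost} is $\sum\|v_B\|^2$.

\begin{lem}\label{two}
Every $v\in\Lambda_m$ has an expansion at $p$ of cost at most $2\|v\|^2$.
\end{lem}

\begin{proof}
Choose a random point $x_B$ in every ball $B\subset B_0$, working upwards. For a singleton there is no choice. A larger ball picks one of its children, uniformly and independently of all other choices, and inherits that child's point. Thus $x_B$ is uniform in $B$. If $B^+$ denotes the parent of $B$, telescoping gives the expansion
\[
v=\one_{B_0}\otimes v(x_{B_0})+\sum_{B\subsetneq B_0}\one_B\otimes\bigl(v(x_B)-v(x_{B^+})\bigr).
\]
The children of a ball $B'$ of size $q>1$ have expected total cost
\[
\frac1p\Bigl(\frac pq\Bigr)^2\sum_{\substack{x,y\in B'\\ \ord(x-y)=q}}\|v(x)-v(y)\|^2,
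\]
which is twice the contribution of the same pairs to \eqref{energy}. The first term has expected cost $|B_0|^{-1}\sum_x\|v(x)\|^2$. By \eqref{tail}, this equals the contribution to \eqref{energy} of the pairs with one point outside $B_0$. So the expected cost is at most $2\|v\|^2$.
\end{proof}

We cannot afford a factor $2$ at every prime, because $m$ may have any number of prime factors. The remedy is that for large $p$ this factor is lost only when $v$ breaks into many small pieces, and a slightly convex cost gains it back.

To see this we need the inner products $g(B,B')=\langle\one_B,\one_{B'}\rangle$. If $B\subset B'$ then $g(B,B')=|B|/|B'|$ by \eqref{tail}. If $B$ and $B'$ are disjoint and the smallest ball containing both has size $q$, then $g(B,B')=-p|B||B'|/q^2$. In particular
\begin{equation}\label{gram}
g(B,B)=1,\qquad |g(B,B')|\leq1/p\quad(B'\neq B).
\end{equation}
Summing in turn over the balls inside $B$, containing $B$, and disjoint from $B$, we find
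\[
\sum_{B'\neq B}g(B,B')^2\leq\sum_{j\geq1}\frac{p^j}{p^{2j}}+\sum_{j\geq1}\frac1{p^{2j}}
+\sum_{j\geq1}\sum_{i\geq0}\frac{(p-1)p^i}{p^{2i+2j}}=\frac2{p-1}\leq\frac4p.
\]
Given an expansion of $v$, put $\pi_B(v)=\sum_{B'}g(B,B')\,v_{B'}\in\Lambda_{m'}\otimes\R$. This vector does not depend on the expansion, since $\langle\pi_B(v),y\rangle=\langle v,\one_B\otimes y\rangle$ for all $y\in\Lambda_{m'}$. By Cauchy--Schwarz, any expansion of cost $S$ satisfies
\begin{equation}\label{coef}
\|\pi_B(v)-v_B\|\leq2\sqrt{S/p}.
\end{equation}

\begin{lem}\label{convex}
Let $0<\epsilon\leq1$ and $0<\eta<\frac12$, and let $K$ be a positive integer with $K^{-\epsilon}\leq\frac12-\eta$. An expansion of $v\in\Lambda_m$ at $p$ of least cost satisfies
\[
\sum_B\|v_B\|^{2+2\epsilon}\leq c\,\|v\|^{2+2\epsilon},
\]
where we may take
\begin{enumerate}
\item[(a)] $c=4$ always;
\item[(b)] $c=\exp\bigl(68K/(\eta p)\bigr)$ if $p\geq34K/\eta$;
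\item[(c)] $c=1$ if $p\geq16\|v\|^4/\epsilon$.
\end{enumerate}
\end{lem}

\begin{proof}
An expansion of least cost exists because $\Lambda_{m'}$ is a lattice. Assume $v\neq0$. Let $\one_{B_i}\otimes v_i$, for $1\leq i\leq k$, be the non-zero terms, ordered so that the numbers $a_i=\|v_i\|^2$ decrease. Put $E=\|v\|^2$ and $T=\sum a_i$. By Lemma \ref{two} we have $T\leq2E$, and (a) follows from $\sum a_i^{1+\epsilon}\leq T^{1+\epsilon}$. Below we use the inequality $(1-x)^{-1-\epsilon}\leq e^{4x}$ for $0\leq x\leq\frac12$.

For (b), write $v=v'+v''$, where $v'$ consists of the terms with $i\leq K$. Put
\[
A=\sum_{i\leq K}a_i,\qquad S=\sum_{i>K}a_i,\qquad X=2\sqrt{KAS/p},
\]
and note that $\sum_{i\leq K}\|v_i\|\leq\sqrt{KA}$. By \eqref{gram} we have $\|v'\|^2\geq(1-K/p)A$. The balls $B_i$ with $i\leq K$ do not occur in our expansion of $v''$, so \eqref{coef} gives $\|\pi_{B_i}(v'')\|\leq2\sqrt{S/p}$ for these $i$. Hence $|\langle v',v''\rangle|\leq X$.

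We claim that
\begin{equation}\label{claim}
S\leq2\|v''\|^2+4X.
\end{equation}
By Lemma \ref{two} there is an expansion $v''=\sum\one_B\otimes y_B$ of cost $S'\leq2\|v''\|^2$. If $S\leq S'$ the claim is clear. Otherwise, applying \eqref{coef} to this second expansion gives $\|y_{B_i}\|\leq4\sqrt{S/p}$ for $i\leq K$. Adding the terms of $v'$ to it produces an expansion of $v$, so by minimality
\[
A+S\leq A+S'+2\sum_{i\leq K}\langle v_i,y_{B_i}\rangle\leq A+S'+4X.
\]
This proves \eqref{claim}.

Since $4X\leq\eta S+16KA/(\eta p)$, we obtain
\[
E\geq\Bigl(1-\frac Kp\Bigr)A+\frac S2-4X
\geq\Bigl(1-\frac{17K}{\eta p}\Bigr)\Bigl(A+\bigl(\tfrac12-\eta\bigr)S\Bigr).
\]
On the other hand $a_i\leq A/K$ for $i>K$, and therefore
\[
\sum a_i^{1+\epsilon}\leq A^{1+\epsilon}+(A/K)^\epsilon S
\leq\Bigl(A+\bigl(\tfrac12-\eta\bigr)S\Bigr)^{1+\epsilon}.
\]
These two inequalities give (b).

For (c), if $k=1$ then $a_1=E$. Suppose $k\geq2$. Lemma \ref{min} gives $a_i\geq1$, so $k\leq T\leq2E$ and $a_i\leq T-1$ for all $i$. Thus
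\[
\sum a_i^{1+\epsilon}\leq T(T-1)^\epsilon\leq T^{1+\epsilon}e^{-\epsilon/(2E)}.
\]
By \eqref{gram} we have $E\geq(1-2E/p)T$. Here $2E/p\leq\frac12$, so $T^{1+\epsilon}\leq E^{1+\epsilon}e^{8E/p}$. Finally, $8E/p\leq\epsilon/(2E)$ by hypothesis.
\end{proof}

\begin{proof}[Proof of the Proposition]
For $v\in\Lambda_m$ let $\ell_m(v)\geq\ell(v)$ be the length computed using only polygons inside $\frac1m\Z/\Z$. The product of a ball in $B_0$ and a polygon in $\frac1{m'}\Z/\Z$ is a polygon. So every expansion at $p$ gives
\begin{equation}\label{sub}
\ell_m(v)\leq\sum_B\ell_{m'}(v_B).
\end{equation}

Let $R$ be large and put $\rho=\log\log R$. Choose
\[
\eta=\frac1\rho,\qquad K=\Bigl\lfloor\frac{\log R}{\rho^4}\Bigr\rfloor,\qquad
\epsilon=\frac{-\log(\frac12-\eta)}{\log K}=\frac{\log2+o(1)}\rho,\qquad
P=\frac{16R^2}\epsilon.
\]
For a prime $p<P$, let $c_p$ be the constant of Lemma \ref{convex}(b) if $p\geq34K/\eta$, and let $c_p=4$ otherwise. Put $c=\prod_{p<P}c_p$. Since $\sum_{p<P}1/p\ll\rho$, we have
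\[
\log c\ll K\rho/\eta\leq(\log R)/\rho^2.
\]

Suppose first that all primes dividing $m$ are less than $P$. Then
\[
\ell_m(v)\leq\Bigl(\prod_{p\mid m}c_p\Bigr)\|v\|^{2+2\epsilon}\qquad\text{for all $v\in\Lambda_m$.}
\]
Indeed, for $m=1$ this says that $|v|\leq|v|^{2+2\epsilon}$ for an integer $v$. Each further prime is handled by \eqref{sub} and parts (a) and (b) of Lemma \ref{convex}.

For general $m$ we claim that $\ell_m(v)\leq c\|v\|^{2+2\epsilon}$ whenever $\|v\|^2\leq R$. We use induction on the number of primes $p\geq P$ dividing $m$. At such a prime Lemma \ref{convex}(c) applies. It shows in particular that $\|v_B\|^2\leq R$ for all $B$, so the induction hypothesis and \eqref{sub} give the claim.

Hence $\ell(D)\leq cR^{1+\epsilon}$, which is the required bound.
\end{proof}

The lower bound in Theorem \ref{length} comes from quadratic residues. Let $m$ be the product of the first $k$ odd primes. Let $Q\subset\frac1m\Z/\Z$ be the set of sums $\sum_{p\mid m}a_p/p$ in which every $a_p$ is a non-zero square modulo $p$. It has $n=\varphi(m)/2^k$ elements, and
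\[
D_k:=\one_Q-\one_{\frac1n\Z/\Z}
\]
has degree zero. Let $\chi_p$ be the Legendre symbol, viewed as a divisor supported on $\frac1p\Z/\Z$. For $f\mid m$ put $\chi_f=\bigotimes_{p\mid f}\chi_p$. Up to a sign, this is the Jacobi symbol modulo $f$.

A polygon meets $\frac1m\Z/\Z$ in the empty set or in a coset of a subgroup, and $\chi_m$ sums to zero on every such coset with more than one point. So the functional $D\mapsto\sum_\alpha\chi_m(\alpha)D(\alpha)$ has absolute value at most $1$ on every polygon. Its value on $\one_Q$ is $n$. Therefore
\[
\ell(D_k)\geq n-1.
\]

To estimate the weight, expand the product
\[
\one_Q=2^{-k}\bigotimes_{p\mid m}\bigl(\chi_p+\one_{\frac1p\Z/\Z}-[0]\bigr).
\]
Its terms are $\pm\chi_f\otimes\one_{\frac1h\Z/\Z}$ with $fh\mid m$, and $G$ acts on each of them by a sign. The Landau function of such a term is $\pm\LL_{\chi_f}(hx)$. For $f>1$ this is a step function of mean zero whose increments are character sums over intervals. By the P\'olya--Vinogradov inequality it is $O(\sqrt f\log m)$, and this bound is trivial for $f=1$. Hence
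\[
w(D_k)\ll2^{-k}\log m\prod_{p\mid m}(\sqrt p+2).
\]
It follows that $w(D_k)\leq W_k:=2^{-k}\sqrt m\,e^{b\sqrt k}$ for an absolute constant $b$. Since $\varphi(m)\geq m/(k+1)$, we get
\[
\ell(D_k)\geq W_k^2\,2^{(1+o(1))k}.
\]
By the prime number theorem $\log W_k\sim\frac12k\log k$, and $W_{k+1}/W_k\leq k^{O(1)}$. Given a large $w$, take $k$ maximal with $W_k\leq w$. Then $k\sim2\log w/\log\log w$ and $W_k=w\,2^{-o(k)}$. This completes the proof of Theorem \ref{length}.

\medskip

Once the length is bounded, Theorem \ref{list} becomes a question about a fixed torus. We need a version for Galois orbits of Lawrence's theorem \cite{La} on the closed subgroups that miss an open set. It is an instance of the familiar equidistribution of torsion points (compare \cite{Bi}). We include a proof to make it clear that it is effective.

\begin{lem}\label{torus}
Let $U\subset\T^n$ be open, and let $Z$ be the set of torsion points whose $G$-orbit misses $U$. Then $Z$ is the set of torsion points of a finite union of torsion cosets. These cosets can be computed if $U$ is a finite union of images of rational open polyhedra.
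\end{lem}

\begin{proof}
We prove the same statement for $Z\cap C$, where $C=\tau+S$ is a torsion coset, by induction on $\dim S$. If none of the finitely many cosets $\sigma C=\sigma\tau+S$ meets $U$, then all torsion points of $C$ lie in $Z$. Otherwise, since $Z$ is stable under $G$, we may assume that $C$ itself meets $U$. If $\dim S=0$ then $Z\cap C$ is empty.

If $\dim S>0$, there is a real trigonometric polynomial
\[
F(y)=1+\sum_{\kappa\neq0}F_\kappa\,e(\kappa(y))
\]
on $S$ that is negative whenever $\tau+y\notin U$. Here $\kappa$ runs over finitely many homomorphisms $S\to\T$. To construct $F$, choose coordinates on $S$ and a point $y^0$ with $\tau+y^0\in U$. Take $\prod_j\cos^{2t}\pi(y_j-y_j^0)$ with $t$ large, subtract half its mean, and rescale.

Let $m$ be the order of $\tau$ and let $\tau+y\in Z\cap C$. Then $F(\sigma y)<0$ for all $\sigma\equiv1\bmod m$. So for some $\kappa\neq0$ the average of $e(\sigma\kappa(y))$ over these $\sigma$ has absolute value at least $1/\sum_{\kappa\neq0}|F_\kappa|$. Let $q$ be the order of $\kappa(y)$. Detecting the congruence with Dirichlet characters and bounding the resulting Gauss sums, we see that this average is at most $\varphi(m)\sqrt q/\varphi(q)$ in absolute value. Thus $q$ is bounded. It follows that $Z\cap C$ lies in finitely many sets $\tau+\ker(q\kappa)$, and each of these is a finite union of torsion cosets of smaller dimension. For polyhedral $U$ every step is effective.
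\end{proof}

\begin{proof}[Proof of Theorem \ref{list}]
The upper bound in Theorem \ref{length} is effective, so it suffices to treat the divisors $D_{\gamma,\delta}$ with a fixed number $\ell$ of terms. Let $U\subset\T^\ell\times\T^\ell$ be the open set of pairs $(y,y')$ that have no zero coordinate and satisfy
\[
\sum_i\psi(y_i)-\sum_i\psi(y_i')>w+1.
\]
Let $C_1,\ldots,C_s$ be the torsion cosets supplied by Lemma \ref{torus}. Given $(\gamma,\delta)$ with $\sum\gamma_i=0$, consider the torsion coset
\[
Y=\{(x\gamma-\delta,\;x'\gamma-\delta):x,x'\in\R\}.
\]
By \eqref{saw}, $D_{\gamma,\delta}$ has weight at most $w$ if and only if no $\sigma Y$ meets $U$. Torsion points are dense in each $\sigma Y$, so this holds if and only if $Y\subset\bigcup C_j$. Each $Y\cap C_j$ is either all of $Y$ or has measure zero in $Y$. The condition is therefore that $Y\subset C_j$ for some $j$.

Now $Y\subset C_j$ means that $(\gamma,0)$ and $(0,\gamma)$ are tangent to $C_j$, and that $(-\delta,-\delta)\in C_j$. The first condition defines a subgroup of $\Z^\ell$. The torsion points satisfying the second are those of a finite union of torsion cosets in $\T^\ell$. These are the required families.
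\end{proof}

To deduce the Corollary, let $\langle a\rangle$ denote the representative of $a\in\Q/\Z$ in $(0,1]$. For irrational $x\in(0,1)$ put
\[
F_\sigma(x)=\#\{j:\langle\sigma\alpha_j\rangle\leq x\}-\#\{j:\langle\sigma\beta_j\rangle\leq x\}.
\]
This differs from $\LL_{\sigma D}$ by a constant. Christol's extension \cite{C} of Landau's criterion states that $M$ exists if and only if $F_\sigma\geq0$ for all $\sigma$. Each $F_\sigma$ begins at $0$ and ends at $d$, and $F_{-\sigma}(1-x)=d-F_\sigma(x)$. As in \cite{RV}, the criterion therefore says that $0\leq F_\sigma\leq d$ for all $\sigma$, that is, $w(D)=d-1$. For $0<a\leq1$, the polygon $\{\nu\alpha=a\}$ contributes $\nu^{-\nu n}(a)_{\nu n}$ to $u_n$. Theorems \ref{list} and \ref{length} now give the rest.

\medskip

For Theorem \ref{geom} we write a product of $\ell$ gamma factors as a product of $\ell-1$ beta integrals.

\begin{proof}[Proof of Theorem \ref{geom}]
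Write $D=D_{\gamma,\delta}$ with $\ell=k+1$ terms, listing the positive $\gamma_i$ first. Then $g_j=\gamma_1+\cdots+\gamma_j$ is positive for $j\leq k$. We are free to replace $\delta$ by $\delta+a\gamma$ with $a$ rational. This twists $\HH_D$ by a rational power of $\lambda$, and the twist is undone by adjoining a root of $\lambda$ to the coordinate ring of $X_\lambda$, which does not change its dimension. We may thus lift the $\delta_i$ to $\Q$ so that the $\delta_i$ and the sums $s_j=\delta_1+\cdots+\delta_j$, for $j\leq k$, are not integers, and so that $s_\ell>0$. Then
\[
c_n:=\prod_{i=1}^\ell\Gamma(\gamma_in+\delta_i)
=\Gamma(s_\ell)\prod_{j=1}^kB(g_jn+s_j,\;\gamma_{j+1}n+\delta_{j+1}).
\]
The integral of $z^{a-1}(1-z)^{b-1}dz$ over the Pochhammer contour equals
\[
(1-e(a))(1-e(b))\,B(a,b).
\]
In our case the factors in front are non-zero and independent of $n$. Put $\mu=\prod\gamma_i^{\gamma_i}$ and
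\[
\omega=\prod_{j=1}^kz_j^{s_j-1}(1-z_j)^{\delta_{j+1}-1}dz_j,
\qquad
\Phi=\mu^{-1}\prod_{j=1}^kz_j^{g_j}(1-z_j)^{\gamma_{j+1}}.
\]
The form $\omega$ is regular on a finite abelian \'etale cover $Y$ of $(\bfP^1\setminus\{0,1,\infty\})^k$. The product of $k$ Pochhammer contours lifts to a compact cycle $\Pi$ in $Y$. For small $\lambda$ we have, up to a non-zero constant,
\[
f(\lambda):=\sum_{n\geq0}c_n\mu^{-n}\lambda^n=\int_\Pi\frac\omega{1-\lambda\Phi}.
\]
Let $X_\lambda=Y\setminus\{\lambda\Phi=1\}$. This family is topologically locally trivial over a dense Zariski open set. Continuing $f$ amounts to transporting $\Pi$, so the span of the branches of $f$ is a subquotient of $H_k(X_\lambda,\C)$. It remains to find $\HH_D$ in this span.

We have $c_{n+1}/c_n=\mu\prod(n+a_j)/\prod(n+b_j)$, where the $a_j,b_j$ are rational non-integers and $\sum[a_j]-\sum[b_j]=D$. Cancel the pairs with $a_i\equiv b_j\bmod\Z$, and call the remaining parameters $\alpha_j,\beta_j$. Each cancelled pair contributes a rational function of $n$ to $c_n$. So there are non-zero polynomials $P_1,P_2$ with
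\[
P_1(\theta)f=P_2(\theta)h,\qquad
h=\sum_{n\geq0}h_n\lambda^n,\quad h_n=\prod_j\frac{(\alpha_j)_n}{(\beta_j)_n}.
\]
With $L$ as in \eqref{op}, the function $Lh$ is constant. Thus differences of branches of $h$ are solutions of $L$.

Suppose that $h$ were single-valued. Being a solution of the Fuchsian operator $\theta L$, it would be rational, with no finite pole other than $1$. Then $h_n$ would agree with a non-zero polynomial in $n$ for large $n$, and the formula for $h_{n+1}/h_n$ would force $D=0$. So some difference of branches is non-zero. By irreducibility, the span of the branches of $h$ contains $\HH_D$.

The operator $P_2(\theta)$ is either injective or zero on $\HH_D$. If it were zero, the monodromy at $1$ would be trivial. The monodromies at $0$ and $\infty$ would then be mutually inverse, and again $D=0$. Hence $P_1(\theta)$ maps the span of the branches of $f$ onto a representation containing a copy of $\HH_D$.
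\end{proof}

We close by showing that the same lists constrain local systems that need not be hypergeometric, or even rigid. The Hodge-theoretic hypothesis below holds for every irreducible summand of the degree $w$ cohomology of a smooth projective family.

\begin{thm}\label{general}
Let $\Sigma\subset\C^\times$ be finite. Let $V$ be an irreducible local system on $\C^\times\setminus\Sigma$ with quasi-unipotent monodromy at $0$ and $\infty$. Suppose that every conjugate of $V$ under $\operatorname{Aut}(\C)$ underlies a polarizable complex variation of Hodge structure with Hodge indices in $[0,w]$. Put $c=\sum_{s\in\Sigma}\rk(T_s-1)$, where $T_s$ is the local monodromy at $s$. Let $e(\alpha_j)$ and $e(\beta_j)$ be the eigenvalues of the monodromy along a large and a small counterclockwise circle about $0$, respectively. Then $D=\sum[\alpha_j]-\sum[\beta_j]$ has weight less than $c(w+1)$.

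In particular, the quotient of the two characteristic polynomials is a product of factors $(t^\nu-\zeta)^{\pm1}$, with $\zeta$ a root of unity, whose number is bounded in terms of $c(w+1)$ alone, whatever the rank of $V$.
\end{thm}

\begin{proof}
Take $x\in\Q/\Z$ different from all $\alpha_j$ and $\beta_j$. Let $V_x$ be the twist of $V$ by the rank one local system on $\C^\times$ with monodromy $e(-x)$. By the Euler characteristic formula, $H^1(\bfP^1,j_*V_x)$ has dimension $c$. It carries a Hodge structure with Hodge numbers $h^i(x)$, $0\leq i\leq w+1$.

Let $\mathcal V_x$ be the Deligne extension of $V_x$ with residues in $[0,1)$. The formula of Dettweiler and Sabbah \cite[\S2.3]{DS}, which is Riemann--Roch for the graded de Rham complex, reads
\[
h^i(x)=\deg\operatorname{gr}_F^{i-1}\mathcal V_x-\deg\operatorname{gr}_F^i\mathcal V_x+b_i.
\]
Since $1$ is not an eigenvalue at $0$ or $\infty$, the term $b_i$ depends only on the Hodge numbers of $V$ and on its local Hodge data at $\Sigma$. In particular it is independent of $x$. Hence $\sum_ii\,h^i(x)-\deg\mathcal V_x$ is constant.

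The residues at $0$ and $\infty$ have eigenvalues $\{x-\beta_j\}$ and $\{\alpha_j-x\}$. By the residue theorem, $\deg\mathcal V_x+\LL_D(x)$ is constant as well. Since $0\leq\sum_ii\,h^i(x)\leq c(w+1)$, we conclude that $\osc\LL_D\leq c(w+1)$. The same argument applies to every conjugate of $V$. The last assertion now follows from Theorem \ref{length}.
\end{proof}

We have not written out the families of Theorem \ref{list} for any $w\geq1$, and the procedure above is far too slow to do so. Nor does Theorem \ref{geom} reach the dimension $w$ that the generalized Hodge conjecture suggests over $\Q$. By the lower bound in Theorem \ref{length}, no construction that spends one dimension on each gamma factor can do better than $w^2$ in general.

\end{document}
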